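\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\E}{\mathsf E}
\newcommand{\I}{\mathsf I}
\newcommand{\D}{\mathsf D}
\newcommand{\TF}{\mathsf{TF}}
\newcommand{\cc}{\mathsf c}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fr}{\mathfrak r}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ex}[1]{\langle #1\rangle_\Psi}
\newcommand{\Tr}{\operatorname{Tr}}
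\newcommand{\Spec}{\operatorname{Spec}}

\title{Asymptotics of the ionization energy and of the excessive negative charge of heavy atoms in a strong magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For heavy atoms in a constant magnetic field of intensity $B$, $Z^2\le B\ll Z^3$, we derive asymptotics of two quantities which vanish in the magnetic Thomas-Fermi theory. The ionization energy of the neutral atom is $(\varkappa+o(1))B^{2/3}$. The maximal excessive negative charge is $(\varkappa+o(1))\bar rB^{2/3}$, where $\bar r\asymp Z^{1/5}B^{-2/5}$ is the Thomas-Fermi radius. The universal constant $\varkappa>0$ comes from a one-dimensional Hartree-type equation describing the surface of the atom.
\end{abstract}

\section{Introduction}

We consider an atom with nuclear charge $Z\in\mathbb N$ and $N$ electrons, i.e.\ the operator
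\begin{equation}\label{H}
\mathsf H_N=\sum_{j=1}^N\Bigl(\bigl((-i\nabla_j-A^0(x_j))\cdot\boldsymbol\sigma_j\bigr)^2-\frac Z{|x_j|}\Bigr)+\sum_{j<k}\frac1{|x_j-x_k|}
\end{equation}
on $\bigwedge^NL^2(\bR^3,\mathbb C^2)$, where $A^0(x)=\frac12Be_3\times x$. Let
\begin{equation}
\E_N=\inf\Spec\mathsf H_N,\qquad \I_N=\E_{N-1}-\E_N\ge0
\end{equation}
be the \emph{ground state energy} and the \emph{ionization energy}. By the HVZ theorem $\E_N$ is an eigenvalue if $\I_N>0$ (see \cite{AHS,Se}). Let $N_c$ be the largest $N$ for which $\E_N$ is an eigenvalue. Then $N_c-Z$ is the \emph{maximal excessive negative charge}.

For $Z^{4/3}\ll B\ll Z^3$ the neutral atom is described to leading order by the equations
\begin{equation}\label{TF}
\rho^\TF=\frac B{2\pi^2}(W^\TF)^{1/2},\qquad W^\TF=Z|x|^{-1}-|x|^{-1}*\rho^\TF .
\end{equation}
Their solution is unique and radial, and it is positive exactly in a ball of radius $\bar r=\mathrm{const}\cdot Z^{1/5}B^{-2/5}$ (Lieb, Solovej and Yngvason \cite[Section IV]{LSY2}). In this theory the neutral atom has zero ionization energy and negative ions do not exist.

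We prove that for the operator \eqref{H} in the limit
\begin{equation}\label{regime}
Z^3/B\to\infty,\qquad B\ge Z^2,
\end{equation}
one has
\begin{equation}\label{main}
\I_Z\sim\varkappa B^{2/3},\qquad N_c-Z\sim\varkappa\,\bar rB^{2/3}\asymp Z^{1/5}B^{4/15},\qquad \varkappa=\tfrac37(6\pi)^{-2/3}w .
\end{equation}
Here $w>0$ is an absolute constant, defined by the equation \eqref{BL}. More generally, for every $N$ from nearly neutral positive ions onward,
\begin{equation}\label{main2}
\I_N=\Bigl(\varkappa B^{2/3}-\frac{N-Z}{\bar r}\Bigr)_++o(B^{2/3}).
\end{equation}
The precise statements are Theorems~\ref{thm-main} and \ref{thm-pot}.

Thus the atom behaves like a conducting ball with capacity $\bar r$ and work function $\varkappa B^{2/3}$. The work function is produced by a dipole layer of thickness $B^{-1/3}$ on the surface, where the semiclassical approximation along the magnetic lines fails. Its local value is proportional to $t^{4/3}$, where $t$ is the absolute value of the cosine of the angle between the normal and the field. The factor $\frac37$ is the mean of $t^{4/3}$ over the sphere.

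The closest earlier results are due to Ivrii \cite{Iv1}, who proved for $Z^{4/3}\le B\le Z^3$ the upper estimates $O(Z^{2/5}B^{1/5})$ for the excessive charge and $O(Z^{4/15}B^{26/45})$ for the ionization energy. They exceed \eqref{main} by powers of $Z^3/B$. The same questions are left open in \cite{Iv2}, where a self-generated field is added to the external one; that paper was our starting point. Avron, Herbst and Simon \cite{AHS} proved that $N_c\ge Z+1$. Seiringer \cite{Se} proved that $N_c\le2Z+o(Z)$ for $B\ll Z^3$, while $N_c\ge2Z-o(Z)$ for $B\gg Z^3$ by \cite{LSY1}. Johnsen and Yngvason \cite{JY} found numerically that the density matrix theory of \cite{LSY1} binds an excessive charge; see also \cite{HS}. For $B=0$ the excessive charge of strictly bound ions and $\I_Z$ are bounded uniformly in $Z$ according to the recent preprint \cite{OAI}. We are not aware of an earlier asymptotic formula for either quantity when $B\ll Z^3$. The picture of a surface dipole layer is familiar from the theory of metals \cite{LK}, and negative ions bound by a gradient term appear in the Thomas-Fermi-von Weizs\"acker theory \cite{BL}.

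\subsection*{Plan of the paper}

In Section~\ref{s2} we study one-dimensional operators, which describe the motion along a magnetic line. Near the Fermi energy their level spacing is of the same order as the work function. So the density near the surface depends on a quantization phase, and we compute its average over this phase. In Section~\ref{s3} we solve the resulting boundary layer equation and prove that $w>0$.

In Section~\ref{s4} we prove that this solution describes the minimizer of the density matrix functional. The averaging is justified because the phase varies rapidly from one magnetic line to another.

In Section~\ref{s5} we pass to the multiparticle problem. The error in our energy estimates is much larger than $\I_N$. We use these estimates only to control fluctuations of the potential, and then add or remove a single electron. Appendix~\ref{sA} contains a pointwise Weyl estimate.

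\subsection*{Unfinished business}

The assumption $B\ge Z^2$ is used only in Section~\ref{s5}. We expect \eqref{main} to hold also for $Z^{4/3}\ll B\le Z^2$, but we do not prove it. Molecules and self-generated fields are not considered, and we neither estimate the remainders nor compute $w$ numerically.

\section{One-dimensional theory: Preparation}\label{s2}

\subsection{Basic estimates}

Let $V\in L^2_{\rm loc}(\bR)$ be real and bounded from above, and let $h_V=-\partial^2-V$. We denote by $n_V$ the kernel of $\one(h_V<0)$ restricted to the diagonal, and we write $\jb z=(1+z^2)^{1/2}$. If the projectors have finite rank, the variational principle gives
\begin{equation}\label{mono}
\int(n_V-n_{\tilde V})(V-\tilde V)\,dz\ge0 .
\end{equation}

\begin{proposition}\label{p-loc}
Let $n$ be the diagonal of an operator $\gamma$ with $\one(h_V<0)\le\gamma\le\one(h_V\le0)$.
\begin{enumerate}
\item[(i)] If $V\le d^{-2}$ on $[z-d,z+d]$, then $n(z)\le Cd^{-1}$. If $V\le-\kappa^2$ there, then $n(z)\le Cd^{-1}e^{-\kappa d}$.
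\item[(ii)] Fix a real $\chi\in C_0^\infty$, $\chi\ne0$. If $M$ is large and $|V-M|\le M^{4/5}$ on $\operatorname{supp}\chi$, then $\int\chi^2n\ge cM^{1/2}$.
\item[(iii)] If $\gamma$ has finite rank and $\varphi$ is real, bounded and Lipschitz, then $-\int\varphi^2Vn\le\int\varphi'^2n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) It suffices to estimate $|\psi(z)|^2$ for unit vectors $\psi$ in the range of $\one(h_V\le0)$. The function $\Psi(\cdot,z')=\cos(z'\sqrt{-h_V})\psi$ solves $\Delta\Psi=-V\Psi$ in the plane, so $\Delta|\Psi|^2\ge-2V|\Psi|^2$. The integral of $|\Psi|^2$ over a disc of radius $d$ is at most $2d$. Its mean over the circle of radius $r\le d$ about $(z,0)$ is at least $J_0(\sqrt2r/d)|\psi(z)|^2$ in the first case and $I_0(\sqrt2\kappa r)|\psi(z)|^2$ in the second, where $J_0,I_0$ are Bessel functions. Both estimates follow.

(ii) Let $\varphi_p=\chi e^{ipz}$ with $p^2\le M/2$. Then $\|(h_V+M-p^2)\varphi_p\|\le CM^{4/5}$, and hence $\|\one(h_V\ge0)\varphi_p\|\le CM^{-1/5}$. Now use $2\pi\int\chi^2n=\int_\bR(\varphi_p,\gamma\varphi_p)\,dp$.

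(iii) If $h_V\psi=e\psi$ with $e\le0$, then $(\varphi\psi,h_V\varphi\psi)=e\|\varphi\psi\|^2+\|\varphi'\psi\|^2\le\|\varphi'\psi\|^2$. We sum over the eigenfunctions.
\end{proof}

The next estimate is proven in Appendix~\ref{sA}.

\begin{proposition}\label{p-weyl}
Let $V\in C^2(\bR)$ be bounded, $\Lambda\ge1$, $|V''|\le\Lambda(1+|V|)$ and $|V'|^2\le\Lambda(1+|V|)^2$. Then at every point
\[
|n_V-\pi^{-1}V_+^{1/2}|\le C\Lambda(\Lambda+|V|)^{-1/2}\log(2+|V|/\Lambda).
\]
\end{proposition}

\subsection{Toy-model: long wells}

Consider a piecewise continuous function
\begin{equation}\label{prof}
U(\tau)=\tau_+^4+f(\tau),\qquad |f|\le C\jb\tau^{1/2},\qquad U\le-E_0\ \text{ for }\tau\le-C .
\end{equation}
We call $U$ a \emph{profile} if one can take $E_0>0$. A profile is \emph{regular} if $U\in C^2$ and $|U^{(j)}|\le C\jb{\tau_+}^{4-j}$ for $j\le2$.

We use the Liouville-Green approximation in the following form. Let $p=\sqrt{V^0}$, where
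\begin{equation}\label{V0}
V^0=0\ \text{ for }\tau\le0,\qquad V^0\ge c\tau^4,\quad|\partial^jV^0|\le C\tau^{4-j}\ \text{ for }\tau>0,\ j\le2 .
\end{equation}
Let $\psi$ be a real solution of $\psi''+(V^0+f+E)\psi=0$. Its Wronskian with $p^{-1/2}\exp(-i\int_0^\tau p)$ is
\[
\mathsf A(\tau)=\Bigl(p^{-1/2}\psi'+\bigl(i+\tfrac{p'}{2p^2}\bigr)p^{1/2}\psi\Bigr)\exp\Bigl(-i\int_0^\tau p\Bigr).
\]
We have $p^{1/2}|\psi|\le|\mathsf A|$ and $|\mathsf A'|=|f+E+p^{1/2}(p^{-1/2})''|\,p^{-1/2}|\psi|$. So for bounded $E$
\begin{equation}\label{LG}
|\mathsf A'|\le C\tau^{-3/2}|\mathsf A|\qquad\text{for }\tau\ge1 .
\end{equation}

Take $V^0=\tau_+^4$ and $E<E_0$. Let $\psi_E$ be the solution of $-\psi''-U\psi=E\psi$ which is positive near $-\infty$ and decays there. By \eqref{LG} we can normalize it by $\mathsf A(+\infty)=\pi^{-1/2}e^{i\theta(E)}$ with a continuous real function $\theta$, that is,
\begin{equation}
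\psi_E(\tau)=\pi^{-1/2}\tau^{-1}\bigl(\sin(\tau^3/3+\theta(E))+o(1)\bigr)\qquad\text{as }\tau\to+\infty .
\end{equation}
Computing the Wronskian of $\psi_E$ and $\psi_{E'}$ at $+\infty$ we get $\sin(\theta(E')-\theta(E))=\pi(E'-E)\int\psi_E\psi_{E'}$. Hence
\begin{equation}\label{theta}
\theta'(E)=\pi\|\psi_E\|^2>0 .
\end{equation}
For a profile we define the \emph{averaged density}
\begin{equation}\label{nbar}
\bar n_U(\tau)=\int_{-\infty}^0\psi_E(\tau)^2\,dE .
\end{equation}

We say that $V_k$ are \emph{long wells} converging to $U$ if the following holds. The function $V_k$ is even with respect to a point $\ell_k\to\infty$. On $(-\infty,\ell_k]$ it equals $V_k^0+f_k$, where $V_k^0$ satisfies \eqref{V0}, $|f_k|\le C\jb\tau^{1/2}$, and $V_k\le-E_0$ for $\tau\le-C$, all uniformly in $k$. Finally, $V_k^0\to\tau_+^4$ and $f_k\to f$ locally uniformly. The \emph{phase} of the well is $\Theta_k=\int_0^{\ell_k}(V_k^0)^{1/2}\,d\tau$.

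\begin{proposition}\label{p-well}
Let $V_k$ be long wells converging to $U$.
\begin{enumerate}
\item[(i)] For $E<E_0$ the solution $\psi_{k,E}$ of $-\psi''-V_k\psi=E\psi$ decaying at $-\infty$ can be normalized so that $\psi_{k,E}\to\psi_E$ in $C^1_{\rm loc}$, $|\psi_{k,E}|\le C\jb\tau^{-1}$ on $(-\infty,\ell_k]$, and $\mathsf A_k(\ell_k)\to\pi^{-1/2}e^{i\theta(E)}$. This is locally uniform in $E$, and it remains true if all $\ell_k=\infty$.
\item[(ii)] Let $\Theta_k\to\alpha$ modulo $\pi/2$. Then locally in $(-\infty,E_0)$ the eigenvalues of $h_{V_k}$ converge to the roots of $\theta(E)+\alpha\in\frac\pi2\bZ$, one to each root. The normalized eigenfunctions are $O(\jb\tau^{-1})$ on $(-\infty,\ell_k]$ and converge to $\psi_E/(\sqrt2\|\psi_E\|)$.
\item[(iii)] Let $E_0>0$ and let $V_k$ depend on a random parameter. Assume that all conditions hold uniformly in this parameter and that $\Theta_k$ becomes equidistributed modulo $\pi/2$. Then the mean of $n_{V_k}$ tends to $\bar n_U$ locally uniformly. For any interval $J\Subset(-\infty,E_0)$ the probability that $h_{V_k}$ has an eigenvalue in $J$ tends to $\min(1,\frac2\pi|\theta(J)|)$.
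\end{enumerate}
\end{proposition}

\begin{proof}
(i) On $(-\infty,-C]$ the logarithmic derivatives $m_k$ and $m$ of the decaying solutions are at least $(E_0-E)^{1/2}$, and $(m_k-m)'+(m_k+m)(m_k-m)=U-V_k$. Hence the solutions decay exponentially and $m_k(-C)\to m(-C)$. This gives the convergence in $C^1_{\rm loc}$, so $\mathsf A_k(\tau)\to\mathsf A(\tau)$ for every fixed $\tau\ge1$. The remaining claims follow from \eqref{LG} and Gronwall's inequality.

(ii) Eigenfunctions are even or odd with respect to $\ell_k$. So $E$ is an eigenvalue if and only if the Pr\"ufer angle $\arg(p^{-1/2}\psi_{k,E}'+ip^{1/2}\psi_{k,E})$ at $\ell_k$ belongs to $\frac\pi2\bZ$. This angle is continuous and strictly increasing in $E$, and by (i) it equals $\Theta_k+\theta(E)+o(1)$ modulo $2\pi$. The norms converge by dominated convergence.

(iii) The second claim follows from (ii). For the first one, Proposition~\ref{p-loc}(i) applied to $V_k-E_1$ shows that the eigenvalues below $-E_1$ contribute $O(e^{-c\sqrt{E_1}})$ on compact sets. The contribution of $(-E_1,0)$ is bounded. If $\Theta_k\to\alpha$ and neither $0$ nor $-E_1$ is a root, it tends to the sum of $\psi_E^2/(2\|\psi_E\|^2)$ over the roots in $(-E_1,0)$. Therefore its mean tends to the average of this sum over $\alpha$, which by \eqref{theta} is
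\[
\frac2\pi\int_{-E_1}^0\frac{\psi_E^2}{2\|\psi_E\|^2}\,\theta'(E)\,dE=\int_{-E_1}^0\psi_E^2\,dE .
\]
Now let $E_1\to\infty$.
\end{proof}

\begin{corollary}\label{c-nbar}
Let $U$ and $\tilde U$ be profiles.
\begin{enumerate}
\item[(i)] The function $\bar n_U$ is continuous and satisfies the estimates of Proposition~\ref{p-loc}(i). If $U_k\to U$ locally uniformly, with uniform constants in \eqref{prof}, then $\bar n_{U_k}\to\bar n_U$ locally uniformly.
\item[(ii)] If $U$ is regular, then $|\bar n_U-\pi^{-1}U_+^{1/2}|\le C\jb\tau^{-7/4}$.
\item[(iii)] We have $\int(\bar n_U-\bar n_{\tilde U})(U-\tilde U)\ge0$ if $U-\tilde U$ is compactly supported, or if both profiles are regular and $U-\tilde U=O(\jb\tau^{1/4})$.
\item[(iv)] Among smooth $g$ equal to $-1$ near $-\infty$ and to $0$ near $+\infty$, the integral $m(g)=\int(12\pi\bar n_{\tau_+^4+g}-12\tau_+^2)\,d\tau$ takes both signs.
\end{enumerate}
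\end{corollary}

\begin{proof}
Let $\chi$ be smooth, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Consider the wells which for $\tau\le\ell$ are given by
\[
\bigl(\tau-\tau^2/(2\ell)\bigr)_+^4+\chi(\tau/\ell)f(\tau),
\]
with $\ell$ uniformly distributed in $[k,k+1]$. Their phase $\frac2{15}\ell^3$ becomes equidistributed, so $\bar n_U$ is the limit of the means of their densities. Therefore it inherits Proposition~\ref{p-loc}(i) and the estimate of the contribution of $E\le-E_1$. The continuity in $U$ then follows from Proposition~\ref{p-well}(i) with $\ell_k=\infty$.

If $U$ is regular, Propositions~\ref{p-weyl} and \ref{p-loc}(i) give $|n_V-\pi^{-1}V_+^{1/2}|\le C\jb\tau^{-7/4}$ on $(-\infty,\ell]$, uniformly for these wells. This proves (ii). Statement (iii) follows from \eqref{mono} by dominated convergence.

For the same reason $m(g)-m(g_0)$ is $6\pi$ times the limit of the mean difference between the numbers of negative eigenvalues of the two wells. A Dirichlet condition at one point changes such a number by at most $1$. So for large $M$ this difference is large and positive if $g\ge g_0$ and $g\ge M$ on $[0,1]$. It is large and negative if $g\le g_0$ and $g\le-\tau^4$ on $[0,M]$.
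\end{proof}

\section{Boundary layer equation}\label{s3}

The Thomas-Fermi equation $U''=12U_+^{1/2}$ has the solution $\tau_+^4$. We replace its semiclassical density $\pi^{-1}U_+^{1/2}$ by the averaged density \eqref{nbar}.

\begin{theorem}\label{thm-BL}
There is exactly one profile $U=\tau_+^4+f$ such that
\begin{equation}\label{BL}
U''=12\pi\,\bar n_U\qquad\text{on }\bR .
\end{equation}
It satisfies $|f^{(j)}|\le C\jb\tau^{1/4-j}$ for $j\le2$, and it has a finite limit $U(-\infty)=-w<0$.
\end{theorem}

\begin{proof}
\emph{Step 1. Truncated problem.} For $f\in H^1(-L,L)$ with $f(L)=0$ let $U=\tau_+^4+f$ on $[-L,L]$, $U=-1$ for $\tau<-L$, and $U=\tau^4$ for $\tau>L$. On the space of such $f$ define
\[
(\mathcal Af,\varphi)=\int_{-L}^L\bigl(f'\varphi'+(12\pi\bar n_U-12\tau_+^2)\varphi\bigr)\,d\tau .
\]
By Corollary~\ref{c-nbar} the map $\mathcal A$ is continuous and $(\mathcal Af-\mathcal Ag,f-g)\ge\|f'-g'\|^2$. A continuous strongly monotone map of a Hilbert space is bijective \cite{Mi}, so $\mathcal Af_L=0$ for some $f_L$. Then $U_L$ solves \eqref{BL} on $(-L,L)$ and $U_L'(-L)=0$. In particular it is convex and non-decreasing there.

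Let $g$ be as in Corollary~\ref{c-nbar}(iv) and $\varphi=f_L-g$. The function $r_g=-g''+12\pi\bar n_{\tau_+^4+g}-12\tau_+^2$ is $O(\jb\tau^{-7/4})$, and $|\varphi(\tau)-\varphi(0)|\le|\tau|^{1/2}\|\varphi'\|$. Hence as $L\to\infty$
\[
\|\varphi'\|^2\le-\int_{-L}^Lr_g\varphi\,d\tau\le-(m(g)+o(1))\varphi(0)+C\|\varphi'\| .
\]
Fix two functions $g$ with opposite signs of $m(g)$ and use the one with $m(g)f_L(0)\ge0$. We get $\|f_L'\|+|f_L(0)|\le C$. So along a subsequence $U_L$ converges locally uniformly to a convex non-decreasing function $U=\tau_+^4+f$ with $|f|\le C\jb\tau^{1/2}$. Let $w=-U(-\infty)\in(-\infty,+\infty]$.

\smallskip
\emph{Step 2. Positivity of $w$.} Assume that $w\le0$. For $E<w$ Proposition~\ref{p-well}(i) applies to $U_L\to U$. By Fatou's lemma $U''\ge12\pi\int_{w-1}^w\psi_E^2\,dE$ as measures, and therefore for every $\tau_1$
\begin{equation}\label{dip}
U(\tau_1)+w\ge12\pi\int_{w-1}^w\int_{-\infty}^{\tau_1}(\tau_1-\tau)\psi_E^2\,d\tau\,dE .
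\end{equation}

Let $E=w-\kappa^2$ with $0<\kappa<1$. Fix $\tau_0\ge1$ with $U(\tau_0)+w\ge2$, and let $\tau_1=\tau_0+2\pi$. By Sturm's theorem $\psi_E$ has a critical point in $[\tau_0,\tau_1]$. By \eqref{LG} we have $|\psi_E|\ge c$ at this point, with $c>0$ independent of $\kappa$.

Let $\tau_E$ be the leftmost critical point of $\psi_E$. Then $U+E>0$ on $[\tau_E,\infty)$, and $\psi_E^2+\psi_E'^2/(U+E)$ is non-increasing there because $U'\ge0$. So $\psi_E(\tau_E)\ge c$. On $(-\infty,\tau_E]$ the function $m=\psi_E'/\psi_E$ satisfies $m'\le\kappa^2-m^2$. This forces $m\le\kappa$, since otherwise $m$ would blow up at a finite point to the left. Thus $\psi_E\ge ce^{-\kappa(\tau_E-\tau)}$ for $\tau\le\tau_E$.

The inner integral in \eqref{dip} is therefore at least $c^2/(4\kappa^2)=c^2/(4(w-E))$, and the outer integral diverges. This contradiction proves that $w>0$.

Now $U_L\le-\min(1,w/2)$ for $\tau\le-C$ and large $L$. So $U$ is a profile, and it solves \eqref{BL} by Corollary~\ref{c-nbar}(i).

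\smallskip
\emph{Step 3. Estimates.} Let $U$ be any profile solving \eqref{BL}. By Corollary~\ref{c-nbar}(i), $U''$ is continuous, decays exponentially at $-\infty$, and is $O(\tau^2)$ at $+\infty$. By \eqref{prof} we have $U'(-\infty)=0$. So $U(-\infty)$ is finite and $U$ is regular. By Corollary~\ref{c-nbar}(ii), for $\tau$ larger than some $\tau_2$,
\[
f''=bf+O(\tau^{-7/4}),\qquad b=\frac{12}{U^{1/2}+\tau^2}\in[5\tau^{-2},7\tau^{-2}] .
\]
For large $M$ the functions $\pm f-M\tau^{1/4}$ are negative at $\tau_2$ and convex wherever they are positive. They grow sublinearly, so they are never positive. Hence $f=O(\tau^{1/4})$, $f''=O(\tau^{-7/4})$ and $f'=O(\tau^{-3/4})$.

\smallskip
\emph{Step 4. Uniqueness.} For two solutions, integration by parts and Corollary~\ref{c-nbar}(iii) give $\|U'-\tilde U'\|^2\le0$. So $\tilde U=U-c$, say with $c\ge0$. Then $0=\bar n_U-\bar n_{\tilde U}=\int_{-c}^0\psi_E^2\,dE$, and $c=0$.
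\end{proof}

From now on $U$, $f$, $w$ and $\theta$ refer to this solution, and $\bar w=\frac37w$. We fix $C_0\ge1$ such that $f\le-w/2$ on $(-\infty,-C_0]$.

\section{Density matrix theory}\label{s4}

\subsection{Preliminary analysis}

We measure lengths in units of $a$ and energies in units of $a^{-2}$, where
\begin{equation}\label{scale}
a=(6\pi/B)^{1/3},\qquad R=\bar r/a\asymp(Z^3/B)^{1/15},\qquad\zeta=aZ=\mathrm{const}\cdot R^5 .
\end{equation}
We write $x=(y,z)\in\bR^2\times\bR$, $s=R-|x|$ and $t=|z|/|x|$. The mean of a function $\Phi$ over the sphere $|x|=r$ is denoted by $[\Phi]_r$.

The potential $W^\TF$ becomes $W_0=R^4\Omega(|x|/R)$ with $\Delta W_0=12W_0^{1/2}-4\pi\zeta\delta_0$. Here $\Omega$ is a fixed function which vanishes for $r\ge1$. The function $\Omega_1=r\Omega$ solves $\Omega_1''=12(r\Omega_1)^{1/2}$ with $\Omega_1(1)=\Omega_1'(1)=0$. So $\Omega'<0$ on $(0,1)$, and $\Omega_1'^2=16\Omega_1^{3/2}(1+O(1-r))$. Consequently for $0<|x|<R$
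\begin{equation}\label{W0}
W_0\asymp s^4R/|x|,\qquad|\nabla^jW_0|\le CW_0\min(|x|,s)^{-j}\quad(j\le2),
\end{equation}
and $W_0=s^4(1+O(s/R))$ for $0<s\le R/2$.

The density matrix functional of \cite{LSY1} is defined on families $0\le\gamma_y\le1$ of operators in $L^2(\bR_z)$. In our units it is
\begin{equation}
\cE(\gamma)=3\int\Tr(-\partial_z^2\gamma_y)\,dy-\int\frac{\zeta\rho}{|x|}\,dx+\frac12\D(\rho,\rho),
\end{equation}
where $\rho=3n$, $n(y,z)=\gamma_y(z,z)$ and $\D(\rho,\rho)=\iint|x-x'|^{-1}\rho(x)\rho(x')\,dxdx'$. By \cite[Section 4]{LSY1}, for every $q$ it has a minimizer under the constraint $\int\rho\le q$, the minimizing density is unique, and the minimum is a convex function of $q$ bounded from below by $-C(\zeta)q^{3/5}$.

Fix a chemical potential $\mu<0$. It follows that $\cE-\mu\int\rho$ has a minimizer. From now on $\gamma$, $n$, $\rho$ and $q=\int\rho$ refer to it. Its density is even in $z$, and the Euler-Lagrange equation is
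\begin{equation}\label{EL}
\one(h_y<0)\le\gamma_y\le\one(h_y\le0),\qquad h_y=-\partial_z^2-u(y,\cdot),\qquad u=\mu+\frac\zeta{|x|}-\frac1{|x|}*\rho .
\end{equation}
Since $u\le\zeta/|x|$, Proposition~\ref{p-loc}(i) gives
\begin{equation}\label{rho}
\rho\le C\bigl(\zeta^{1/2}|x|^{-1/2}+|x|^{-1}\bigr).
\end{equation}
Hence $u\in C^1(\bR^3\setminus0)$ and $u\to\mu$ at infinity. In this section $R\to\infty$, and constants may depend on $\mu$.

\begin{theorem}\label{thm-DM}
Fix $\mu<0$ and let $E_0=\min(|\mu|,w/2)$.
\begin{enumerate}
\item[(i)] $u((R-s)\omega)\to t^{4/3}U(t^{-1/3}s)$ in $L^1(\bS^2_\omega)$, locally uniformly in $s$.
\item[(ii)] Let $\eta>0$. Let $Y_\pm$ be the set of $y$ with $\frac12R\le|y|\le\frac34R$ for which $h_y$ has an eigenvalue $e$ with $\pm e\in[\eta/2,3\eta]$. Then $|Y_-|\ge c_\eta R^2$ for large $R$. The same holds for $Y_+$ if $\eta\le E_0/4$. The constant $c_\eta>0$ does not depend on $\mu$.
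\item[(iii)] $q=\zeta+(\bar w+\mu+o(1))R$. Moreover $\int_{|x|\ge3R/2}\rho=o(R)$ and $[u_+]_{2R}\to0$.
\end{enumerate}
\end{theorem}

The rest of this section is the proof.

\subsection{Approximate solution}

Let $F(s,t)=t^{4/3}f(t^{-1/3}s)$ and let $\delta>0$ be small. We define
\begin{equation}
W=W_0+\mu+\chi(|x|/R)\,\vartheta(t/\delta)\,\bigl(F(s,t)-\mu\bigr).
\end{equation}
Here $\chi$ and $\vartheta$ are smooth with values in $[0,1]$. The function $\chi$ is supported in $(\frac12,2)$ and equals $1$ near $1$, while $\vartheta=0$ on $[0,1]$ and $\vartheta=1$ on $[2,\infty)$. Let $n_W(y,\cdot)$ be the density corresponding to $W(y,\cdot)$, and set
\[
\fr=12\pi n_W-12W_0^{1/2}-\Delta(W-W_0),\qquad\Sigma_\delta=\{\omega\in\bS^2:\ t\le3\delta\text{ or }t\ge1-\delta\}.
\]
Below, constants do not depend on $\delta$ unless this is indicated, and $R\ge R(\delta)$.

\begin{proposition}\label{p-res}
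Fix $L\ge1$.
\begin{enumerate}
\item[(i)] We have
\[
|\fr|\le C_\delta\jb s^{-7/4}+C|y|^{-1}\one(|y|\le1,\ |x|\le R),
\]
and $|\fr|\le Ce^{-c_\delta|s|}$ for $|x|\ge2R$. In the zone $|s|\le L$ one can replace $C_\delta$ by a constant $C$ independent of $\delta$ and $L$, provided $R\ge R(\delta,L)$.
\item[(ii)] Let $x_R$ be points with $|s|\le L$ and $x_R/|x_R|\notin\Sigma_\delta$. Then $\fr(x_R+\cdot)\to0$ weakly in $L^2_{\rm loc}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By Theorem~\ref{thm-BL}, $|\partial_s^jF|\le C\jb s^{1/4-j}$ for $j\le2$, uniformly in $0<t\le1$. For $t\ge\delta$ differentiation in $t$ preserves these estimates, with constants $C_\delta$, as long as the total order is at most $2$. So the first and second derivatives of $W-W_0$ are bounded, and for $R/2\le|x|\le2R$
\begin{equation}\label{lap}
\Delta(W-W_0)=\chi\vartheta\,\partial_s^2F+O_\delta\bigl(R^{-1}\jb s^{-3/4}\bigr).
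\end{equation}
By \eqref{W0}, Proposition~\ref{p-weyl} applies on each line with $\Lambda=C(1+|y|^{-2})$. Also $|W_+^{1/2}-W_0^{1/2}|\le C\jb s^{-7/4}$. This proves (i) for $s\ge0$. For $-2C_0\le s\le0$ we have $n_W\le C$ by Proposition~\ref{p-loc}(i).

For $s\le-C_0$ we have $W\le-E_0t^{4/3}$, and $W=\mu$ if in addition $t\le\delta$. So for $s\le-2C_0$ Proposition~\ref{p-loc}(i) with $d=|s|/2$ gives $n_W\le Ce^{-c_\delta|s|}$. Let also $|s|\le L$ and $R\ge R(\delta,L)$. If $t\le\delta/2$, the same choice of $d$ gives $n_W\le Ce^{-c|s|}$. If $t\ge\delta/2$, take $d=|s|/(4t)$. On this segment $t$ changes by $o(1)$ and $s$ changes by at most $|s|/2$. Hence $n_W\le Ce^{-ct^{2/3}d}\le Ce^{-c'|s|}$.

(ii) The line through $y$ meets the sphere $|x|=R$ at $z=\pm z_0(y)$. Let $t_0=z_0/R$ stay in a compact subset of $(2\delta,1)$, and put $\tau=t_0^{2/3}(z_0-z)$. Then $s\asymp\tau$ for $0\le z\le z_0$, and $s=t_0^{1/3}\tau+o(1)$ for bounded $\tau$. By \eqref{W0} the functions $t_0^{-4/3}W(y,\cdot)$ of $\tau$ are long wells converging to $U$, with $V^0=t_0^{-4/3}W_0$ and with the constant $E_0$ of Theorem~\ref{thm-DM}. Their phase is
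\begin{equation}\label{phase}
\Theta(y)=R^3S(|y|/R),\qquad S(r)=\int_0^\infty\Omega^{1/2}\bigl(\sqrt{r^2+z^2}\bigr)\,dz .
\end{equation}
The function $\Omega^{1/2}$ is $C^1$ on $(0,\infty)$ and has a negative derivative on $(0,1)$. So $S\in C^1(0,1)$ and $S'<0$. On a square of fixed size the radial derivative of $\Theta$ is therefore of order $R^2$ and constant up to a factor $1+o(1)$. Hence $\Theta$ becomes equidistributed modulo $\pi/2$ on each such square.

By Proposition~\ref{p-well}(iii) the mean of $n_W$ over the square is $t_0^{2/3}\bar n_U(\tau)+o(1)$, locally uniformly in $\tau$. By \eqref{lap}, $\Delta W=t_0^{2/3}U''(\tau)+o(1)$. Since $\fr$ is locally bounded, \eqref{BL} gives the claim.
\end{proof}

Let $v=u-W$ and $X=R^{-1}\|\nabla v\|$. The function $v$ is even in $z$, and it is the Newtonian potential determined by $\Delta v=12\pi(n-n_W)+\fr$. Therefore
\begin{equation}\label{id}
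\|\nabla v\|^2+12\pi\int\cM(y)\,dy=-\int\fr\,v\,dx,\qquad\cM(y)=\int(n-n_W)v\,dz .
\end{equation}
Let $h_y^W=h_y+v$ and $\gamma^W_y=\one(h_y^W<0)$. Then
\[
\cM=\Tr h_y^W(\gamma_y-\gamma_y^W)+\Tr h_y(\gamma_y^W-\gamma_y).
\]
The first term is non-negative. So by \eqref{EL}
\begin{equation}\label{M}
\cM(y)\ge\Tr h_y(\gamma_y^W-\gamma')\qquad\text{for all }0\le\gamma'\le1 .
\end{equation}
In particular $\cM\ge0$. Since $\|\fr\|_{L^{6/5}}\le C_\delta R^{5/3}$, the Sobolev inequality gives
\begin{equation}\label{crude}
\|v\|_{L^6}\le C\|\nabla v\|\le C_\delta R^{5/3}.
\end{equation}

\subsection{Rough estimate to the minimizer}

The Dirichlet integral alone does not control $v$ on the surface well enough. We use screening: a large value of $v$ changes the density, and this creates an electric field.

\begin{proposition}\label{p-rough}
For $\Sigma=\bS^2$ and for $\Sigma=\Sigma_{\delta'}$ with any fixed $\delta'>0$ we have, for large $R$,
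\[
\int_\Sigma|v(R\omega)|\,d\omega\le C|\Sigma|^{1/5}(1+X^{8/5}).
\]
\end{proposition}

\begin{proof}
Fix $\omega\in\bS^2$. For integers $0\le j\le R/2$ let $B_j(r)$ be the ball of radius $r$ centered at $(R-j)\omega$. Let $v_j$ be the mean of $v$ over $B_j(4)$, and put
\[
g_j=\|\nabla v\|_{L^2(B_j(4))},\qquad g^2=\sum_jg_j^2,\qquad M=|v_0|.
\]
We claim that
\begin{equation}\label{column}
M\le C(1+g^{8/5}).
\end{equation}

We may assume that $M$ is large and $g^2\le M^{5/4}$. Let $J=\epsilon_0M^{1/4}$ with a small constant $\epsilon_0$. Then $J\le R/2$ by \eqref{crude}. Consider $J/2\le j\le J$. By the Poincar\'e inequality $|v_j-v_0|\le CJ^{1/2}g\le CM^{3/4}$. On $B_j(4)$ we have
\[
|W|\le M/4,\qquad|\nabla W|\le CM^{3/4},\qquad\Delta W\asymp\epsilon_0^2M^{1/2}.
\]
Since $\Delta v=12\pi n-\Delta W\ge-CM^{1/2}$, the mean value inequality gives $v\le v_0+CM^{3/4}$ on $B_j(3)$.

If $v_0=-M$, then $u\le0$ on $B_j(3)$. By Proposition~\ref{p-loc}(i), $n\le C$ on $B_j(2)$, so $\Delta v\le-c\epsilon_0^2M^{1/2}$ there.

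If $v_0=M$, then $u\le2M$ on $B_j(3)$, so $|\Delta v|\le CM^{1/2}$ on $B_j(2)$. Hence on $B_j(1)$ the function $u$ differs by $O(M^{3/4})$ from a constant in $[M/2,2M]$. By Proposition~\ref{p-loc}(ii) the integral of $n$ against a fixed bump function is at least $cM^{1/2}$. If $\epsilon_0$ is small, the same holds for $\Delta v$.

In both cases, testing $\Delta v$ with a bump function gives $g_j^2\ge cM$. Summing over $j$ we get $g^2\ge cM^{5/4}$, which is \eqref{column}.

By the trace inequality the integral of $|v|$ over $\{|x|=R\}\cap B_0(1)$ is at most $C(M+g)$. Let $R\omega$ run over the points of a maximal $1$-separated subset of the sphere which lie within distance $1$ of $R\Sigma$. There are $O(|\Sigma|R^2)$ of them. The corresponding balls have bounded overlap, so the sum of all $g^2$ is $O(R^2X^2)$. H\"older's inequality finishes the proof.
\end{proof}

\subsection{Advanced estimate to the minimizer}

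\begin{proposition}\label{p-adv}
If $\delta=\delta(R)\to0$ sufficiently slowly, then $X\to0$ and $\int\cM\,dy=o(R^2)$.
\end{proposition}

\begin{proof}
Fix $\delta$ and $L$, and consider the right-hand side of \eqref{id}. By Proposition~\ref{p-res}(i) and the Sobolev inequality, the term with $|y|^{-1}$ and the zones $|x|\le R/2$ and $|x|\ge2R$ contribute $O_\delta(R^{5/6}\|\nabla v\|)=o(R^2)X$.

For $R/2\le r\le2R$ we have
\begin{equation}\label{rad}
|v(r\omega)|\le|v(R\omega)|+|R-r|^{1/2}\mathsf g(\omega),\qquad\|\mathsf g\|_{L^2(\bS^2)}\le2X,
\end{equation}
where $\mathsf g^2=\int_{R/2}^{2R}|\nabla v(r\omega)|^2\,dr$. Let $P=R^2(1+X^{8/5})$. By Propositions~\ref{p-res}(i) and \ref{p-rough} the zone $|s|\ge L$ contributes at most $C_\delta L^{-1/4}P$. The part of the zone $|s|\le L$ with directions in $\Sigma_\delta$ contributes at most $C\delta^{1/5}P$.

We cover the rest by $O_L(R^2)$ unit cubes $\square$ of a lattice. By Proposition~\ref{p-res}(ii) and the compactness of the embedding $H^1(\square)\subset L^2(\square)$,
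\[
\Bigl|\int_\square\fr\,v\,dx\Bigr|\le o(1)\bigl(\|\nabla v\|_{L^2(\square)}+\|v\|_{L^1(\square)}\bigr)
\]
uniformly over these cubes. The sum is $o(1)P$. Altogether
\[
X^2+R^{-2}\int\cM\,dy\le\bigl(C\delta^{1/5}+C_\delta L^{-1/4}+o(1)\bigr)(1+X^{8/5}).
\]
Let $R\to\infty$ and then $L\to\infty$. The upper limit of the left-hand side is at most $C\delta^{1/5}$, and a diagonal choice of $\delta$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-DM}(i), (ii)]
Take $\delta(R)$ as in Proposition~\ref{p-adv}. Fix $\delta'>0$ and consider the annulus $\delta'\le t_0(y)\le1-\delta'$. Let $v_S(y)=v(y,z_0(y))$.

Let $Y_\pm^W$ be the set of $y$ for which $h_y^W$ has an eigenvalue $e$ with $\pm e\in(\eta,2\eta)$. For the sign $+$ we require that $2\eta t_0^{-4/3}$ stays below $E_0$. By Proposition~\ref{p-well}(iii) and the equidistribution of \eqref{phase}, for large $R$ each of these sets occupies an area at least $c(\eta,\delta')>0$ in every unit square meeting the annulus. This constant is determined by $\theta$, so it does not depend on $\mu$.

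Let $\psi$ be the corresponding normalized eigenfunction. By Proposition~\ref{p-well}(ii), $|\psi|\le C\jb{|z|-z_0}^{-1}$. Since $v$ is even in $z$, Hardy's inequality gives
\begin{equation}\label{hardy}
\|(v(y,\cdot)-v_S(y))\psi\|\le C\|\partial_zv(y,\cdot)\| .
\end{equation}
We take $\gamma'=\gamma_y^W\pm|\psi\rangle\langle\psi|$ in \eqref{M}, that is, we fill an empty level or empty a filled one. This gives $\cM\ge\pm(\psi,v\psi)-2\eta$. Hence
\[
\pm v_S(y)\le2\eta+\cM(y)+C\|\partial_zv(y,\cdot)\|\qquad\text{for }y\in Y^W_\pm .
\]
Let $\square$ be a unit square and let $\bar v$ be the mean of $v_S$ over it. By the trace and Poincar\'e inequalities $\int_\square|v_S-\bar v|\le C\|\nabla v\|_{L^2(\square\times\bR)}$. Averaging the previous inequality over $\square\cap Y_\pm^W$ we obtain
\[
\int_\square|v_S|\,dy\le2\eta+C(\eta,\delta')\Bigl(\int_\square\cM\,dy+\|\nabla v\|_{L^2(\square\times\bR)}\Bigr).
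\]
We sum over the squares, apply Proposition~\ref{p-adv}, and let $\eta\to0$. It follows that the integral of $|v_S|$ over the annulus is $o(R^2)$. The remaining part of the sphere is covered by Proposition~\ref{p-rough}. Since $\delta'$ is arbitrary, $[\,|v|\,]_R\to0$. Statement (i) now follows from \eqref{rad} and the definition of $W$.

For (ii) we use the annulus $\frac12R\le|y|\le\frac34R$, where $t_0^{-4/3}<2$. By \eqref{hardy}, $\|(h_y-e)\psi\|=\|v\psi\|\le\eta/2$ for all $y\in Y_\pm^W$ outside a set of area $o(R^2)$. The spectrum of $h_y$ below $|\mu|$ is discrete, so these $y$ belong to $Y_\pm$.
\end{proof}

\subsection{Endgame: exterior zone}

\begin{proof}[Proof of Theorem~\ref{thm-DM}(iii)]
Let $G_r(x)=(r^{-1}-|x|^{-1})_+$. Fix $L\ge C_0+1$, and put $r_L=R+L$ and $G=G_{r_L}$. By Newton's theorem
\begin{equation}\label{newton}
[u]_{r_L}=\mu+\frac{\zeta-q}{r_L}+\cT,\qquad\cT=\int G\rho\,dx .
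\end{equation}
By (i), $[u]_{r_L}\to\int_0^1F(-L,t)\,dt$, and this integral tends to $-\bar w$ as $L\to\infty$. We will prove that
\begin{equation}\label{tail}
\lim_{L\to\infty}\limsup_{R\to\infty}\cT=0 .
\end{equation}
This gives the formula for $q$. It also gives the estimate of the exterior charge, since $G\ge c/R$ for $|x|\ge3R/2$. Further, $[u_+]_{r_L}\to0$ and $[u_+]_{r_L-1}\to0$ by (i). The function $u_+$ is subharmonic away from $0$ and compactly supported, so $[u_+]_r$ is non-increasing and $[u_+]_{2R}\to0$.

\smallskip
(a) \emph{The zone where $u$ is not very negative.} Let $\Phi$ be convex, non-decreasing and zero near $\mu$. Green's formula gives
\[
\int G_r\bigl(4\pi\Phi'(u)\rho+\Phi''(u)|\nabla u|^2\bigr)dx=4\pi[\Phi(u)]_r .
\]
Fix $0<\eta<|\mu|$. We let $\Phi$ approximate $(u+\eta)_+$, then $u_+$, and then the function with $\Phi''=\one_{(0,1)}$. As $R\to\infty$ we get
\begin{equation}\label{kato}
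\int_{u>-\eta}G\rho\le\eta+o(1),\qquad\int_{u>0}G\rho=o(1),\qquad\int_{0<u<1}G_{r_L-1}|\nabla u|^2=o(1).
\end{equation}

(b) \emph{The vicinity of $\{u\ge1\}$.} Let $d(x)$ be the distance from $x$ to this set along the magnetic line. Assume that $d(x)<1$ and $u(x)\le0$. Then $\rho(x)\le C/d(x)$ by Proposition~\ref{p-loc}(i). Also $u$ passes from $0$ to $1$ on a segment of length $d(x)$. So by the Cauchy-Schwarz inequality
\[
\rho(x)\le\frac C{d(x)}\le C\int_{|z'-z|\le1}\bigl(|\partial_zu|^2\one(0<u<1)\bigr)(y,z')\,dz' .
\]
Since $G(x)\le G_{r_L-1}(x')$ for $|x-x'|\le1$, we conclude from \eqref{kato} that $\int_{d<1}G\rho=o(1)$.

\smallskip
(c) \emph{The classically forbidden zone.} Let $\varphi_0=G^{1/2}\min(1,(|x|-r_L)_+)$. We have $|\nabla G|\le G/(|x|-r_L)$, and so
\[
|\nabla\varphi_0|^2\le\tfrac14\eta G+C_\eta R^{-2}\one_{\mathcal S},\qquad\mathcal S=\{r_L\le|x|\le r_L+C_\eta\}.
\]
We apply Proposition~\ref{p-loc}(iii) on each line with $\varphi=\min(1,d)\varphi_0$. This function vanishes where $u\ge1$. Therefore
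\[
\eta\int_{u\le-\eta}\varphi^2\rho\le\int_{u>0}G\rho+2\int_{d<1}G\rho+2\int|\nabla\varphi_0|^2\rho .
\]
Outside $\{d<1\}\cup\mathcal S$ we have $\varphi^2=G$. Combining (a), (b) and the last inequality we get
\[
\cT\le\eta+\tfrac12\cT+C_\eta R^{-2}\int_{\mathcal S}\rho+o(1).
\]

Finally, $(r[u]_r)''=4\pi r[\rho]_r$. So $R^{-2}\int_{\mathcal S}\rho$ is bounded by a constant times the second difference of $R^{-1}r[u]_r$ at $r_L$ with step $C_\eta+1$. By (i) this difference tends to $0$ when $R\to\infty$ and then $L\to\infty$. Since $\eta$ is arbitrary, \eqref{tail} follows.
\end{proof}

\section{Applications to the multiparticle problem}\label{s5}

\subsection{Preliminary remarks}

After the scaling \eqref{scale} the operator $a^2\mathsf H_N$ becomes
\[
H_N=\sum_j\bigl(T_j-\zeta|x_j|^{-1}\bigr)+a\sum_{j<k}|x_j-x_k|^{-1},
\]
where $T$ is the free Pauli operator with the field $\beta=6\pi/a$. We put $E_N=a^2\E_N$ and $I_N=a^2\I_N$. Let $\varepsilon=\beta^{-1/2}$ be the magnetic length. The assumption $B\ge Z^2$ means that
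\begin{equation}\label{eps}
\zeta\varepsilon\le1,\qquad\text{and so}\qquad\varepsilon\le CR^{-5},\quad a=6\pi\varepsilon^2 .
\end{equation}
We keep $\mu<0$ fixed and take $R$ so large that $q\le2\zeta$. In this section constants do not depend on $\mu$.

We have $T=-\partial_z^2+T_\perp$ and $T_\perp\ge2\beta\Pi^\perp$, where $\Pi$ is the projector on the kernel of $T_\perp$. Moreover $\Pi=3a^{-1}\int|\chi_y\rangle\langle\chi_y|\,dy$, where the coherent states $\chi_y\in L^2(\bR^2,\mathbb C^2)$ satisfy $|\chi_y(y')|^2=\frac\beta{2\pi}e^{-\beta|y-y'|^2/2}$. Also $|(\Pi\psi)(y)|^2=3a^{-1}|(\chi_y,\psi)|^2$.

Let $\lambda=(x_0,\ell)$, let $g_\lambda$ be the characteristic function of the ball with center $x_0$ and radius $\ell$, and let $d\lambda=\pi^{-1}\ell^{-5}\,dx_0d\ell$. The Fefferman-de la Llave formula \cite{FL} reads
\[
|x-x'|^{-1}=\int g_\lambda(x)g_\lambda(x')\,d\lambda=K_>(x-x')+K_<(x-x'),
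\]
where the two terms correspond to $\ell\ge\varepsilon$ and $\ell<\varepsilon$. Both are non-negative and positive definite, and
\[
K_>(0)=\tfrac43\varepsilon^{-1},\qquad|\nabla K_>|\le C(\varepsilon+|x|)^{-2},\qquad K_<\le|x|^{-1}\one(|x|\le2\varepsilon).
\]
So \eqref{rho}, \eqref{eps} and $q\le2\zeta$ give
\begin{equation}\label{K}
0\le K_<*\rho\le C\varepsilon,\qquad|\nabla K_>*\rho|\le C\varepsilon^{-1}.
\end{equation}

Let $\nu=a\sum_j\delta_{x_j}$. Our $\D$-term is the multiplication operator
\[
\cD=\int_{\ell\ge\varepsilon}\Xi_\lambda^2\,d\lambda,\qquad\Xi_\lambda=\int g_\lambda\,d(\nu-\rho).
\]
The Fourier transform of $K_>$ is
\[
16\pi|k|^{-2}\int_{\varepsilon|k|}^\infty\frac{(\sin r-r\cos r)^2}{r^5}\,dr\asymp|k|^{-2}(1+\varepsilon^2|k|^2)^{-1}.
\]
Therefore, if $\varphi$ is supported in $\{|x|\le4R\}$ and $|\nabla^j\varphi|\le CR^{-j}$ for $j\le2$, then
\begin{equation}\label{dual}
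\Bigl|\int\varphi\,d(\nu-\rho)\Bigr|\le C(R\cD)^{1/2}.
\end{equation}

\subsection{Estimates from above and from below}

We call a unit vector $\Psi$ in the spectral subspace of $H_N$ for $[E_N,E_N+\varepsilon]$ a \emph{near ground state}, and we write $\ex\cdot$ for expectations. Let $\Gamma$ be its one-particle density matrix and $\rho_\Psi$ its density. The operators $\Gamma_y=\langle\chi_y|\Gamma|\chi_y\rangle$ in $L^2(\bR_z)$ satisfy $0\le\Gamma_y\le1$. Put
\[
\cX(y)=\Tr(h_y\Gamma_y)-\Tr^-h_y\ge0,
\]
where $\Tr^-$ denotes the sum of the negative eigenvalues.

\begin{proposition}\footnote{Cf.\ Sections 5 and 8 of \cite{LSY1}. We need a smaller error and the two additional terms.}\label{p-en}
Let $Q=aN-q\ge0$. For large $R$ every near ground state satisfies
\begin{equation}\label{fluct}
\ex\cD+\int\cX\,dy\le3|\mu|Q+C .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Upsilon=\zeta\min(|x|^{-1},\varepsilon^2|x|^{-3})$. By \eqref{eps}
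\begin{equation}\label{ups}
\int\Upsilon\,\bigl(\zeta^{1/2}|x|^{-1/2}+|x|^{-1}\bigr)\,dx\le C .
\end{equation}
By \eqref{EL}, $\cE(\gamma)=3\int\Tr^-h_y\,dy+\mu q-\frac12\D(\rho,\rho)$.

\smallskip
\emph{Estimate from above.} By Lieb's variational principle \cite{L1}, and since $\inf\Spec T=0$,
\[
E_N\le\Tr\bigl((T-\zeta|x|^{-1})\Gamma'\bigr)+\tfrac12a\D(\rho_{\Gamma'},\rho_{\Gamma'})\qquad\text{if }0\le\Gamma'\le1,\ \Tr\Gamma'\le N .
\]
We take $\Gamma'=3a^{-1}\int|\chi_y\rangle\langle\chi_y|\otimes\gamma_y\,dy$, whose trace is $q/a\le N$. Then $a\rho_{\Gamma'}$ is the convolution of $\rho$ with $|\chi_0|^2$ in $y$. This convolution does not increase $\D$. By Jensen's inequality it turns $\zeta|x|^{-1}$ into a function which is at least $\zeta(|x|^2+2\varepsilon^2)^{-1/2}\ge\zeta|x|^{-1}-\Upsilon$. So \eqref{rho} and \eqref{ups} give $aE_N\le\cE(\gamma)+C$.

\smallskip
\emph{Estimate from below.} We drop $K_<$ from the interaction and complete the square:
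\begin{equation}\label{sq}
aH_N\ge\mu aN+a\sum_j(T-\tilde u)_j+\tfrac12\cD-\tfrac12\D(\rho,\rho)-C\varepsilon aN .
\end{equation}
Here $\tilde u=\mu+\zeta|x|^{-1}-K_>*\rho\le u+C\varepsilon$.

Write $\tilde u=u_1+u_2$ with $u_2=\zeta(|x|^{-1}-\varepsilon^{-1})_+$. For $\psi$ in the range of $\Pi$ we have
\[
2\beta\|\Pi^\perp u_1\psi\|^2\le(u_1\psi,T_\perp u_1\psi)\le\||\nabla u_1|\psi\|^2 .
\]
We apply the Cauchy-Schwarz inequality to the off-diagonal blocks of $u_1$ and $u_2$ and get
\[
\tilde u\le\Pi\bigl(\tilde u+u_2+\beta^{-2}|\nabla u_1|^2\bigr)\Pi+\Pi^\perp\bigl(2\zeta|x|^{-1}+\beta/2\bigr)\Pi^\perp .
\]
By \eqref{eps} and \eqref{K} the first bracket does not exceed $u+3\Upsilon+C\varepsilon$.

On the range of $\Pi^\perp$ we have $T\ge\frac14(-i\nabla-A)^2+\frac54\beta$, where $A$ is the rescaled vector potential. By the Lieb-Thirring inequality the contribution of this subspace to \eqref{sq} is at least
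\[
-Ca\int\bigl(2\zeta|x|^{-1}-\tfrac34\beta\bigr)_+^{5/2}dx=-C'(\zeta\varepsilon)^3\ge-C' .
\]

The range of $\Pi$ contributes at least $3\int\Tr((h_y-3\Upsilon)\Gamma_y)\,dy-C\varepsilon aN$. Writing $h_y-3\Upsilon$ as the half-sum of $h_y$ and $h_y-6\Upsilon$ we get
\[
\Tr\bigl((h_y-3\Upsilon)\Gamma_y\bigr)\ge\Tr^-h_y+\tfrac12\cX(y)-3\int\Upsilon\,n_{u+6\Upsilon}\,dz .
\]
Since $u+6\Upsilon\le7\zeta/|x|$, the density $n_{u+6\Upsilon}$ also satisfies \eqref{rho}, and \eqref{ups} applies. We arrive at
\[
a\ex{H_N}\ge\cE(\gamma)+\mu Q+\tfrac12\ex\cD+\tfrac32\int\cX\,dy-C-C\varepsilon Q .
\]
Together with the estimate from above this gives \eqref{fluct}.
\end{proof}

\subsection{Adding and removing one electron}

\begin{proposition}\label{p-one}
Let $Q/R\to Q_0\in(0,\infty)$ and $\eta>0$. Then
\begin{align}
\limsup I_N&\le|\mu|+3\eta+C_\eta(|\mu|Q_0)^{1/2},\label{rem}\\
\liminf I_{N+1}&\ge|\mu|-3\eta-C_\eta(|\mu|Q_0)^{1/2},\label{add}
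\end{align}
where in \eqref{add} we assume that $\eta\le\frac14\min(|\mu|,w/2)$.
\end{proposition}

\begin{proof}
Let $\Psi$ be a near ground state of $H_N$. Let $Y$ be one of the sets $Y_\pm$ of Theorem~\ref{thm-DM}(ii). For $y\in Y$ let $e$ be the lowest eigenvalue of $h_y$ with $\pm e\in[\eta/2,3\eta]$, let $\psi_y$ be its normalized eigenfunction, and put $\phi_y=\chi_y\otimes\psi_y$.

\smallskip
\emph{Step 1. The commutator.} By \eqref{rho} we have $|\nabla u|\le CR^3$ for $|x|\ge R/4$. Since $\chi_y$ is a Gaussian of width $\varepsilon$ and $|y|\ge R/2$,
\[
\|(T-u-e)\phi_y\|\le C\varepsilon R^3=o(1).
\]
Let $H=\bigoplus H_N$ act in the Fock space. Let $\cc(\phi)=\int\overline{\phi(x)}\cc_x\,dx$ be the annihilation operators, with summation over spin understood. Recall that $\|\cc(\phi)\|=\|\phi\|$. For $\cc=\cc(\phi_y)$ we have, in the sense of forms,
\begin{equation}\label{comm}
[\cc,H]=(\mu+e)\cc+\mathsf B+o(1),\qquad\mathsf B=\int\overline{\phi_y(x)}\,\Phi(x)\,\cc_x\,dx .
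\end{equation}
Here $o(1)$ refers to the operator norm, and $\Phi=|x|^{-1}*(\nu-\rho)$ is the fluctuation of the potential. We claim that
\begin{equation}\label{B}
|\ex{\cc^*\mathsf B}|\le C\cJ(y),\qquad\operatorname{Re}\ex{\mathsf B\cc^*}\le C\cJ(y),
\end{equation}
where\footnote{The use of the decomposition into balls to estimate correlations follows Bach \cite{Ba}.}
\[
\cJ(y)=\int_{\ell\ge\varepsilon}\|g_\lambda\phi_y\|\,\|\Xi_\lambda\Psi\|\,d\lambda+a\int\rho_\Psi(x')\,\|K_<(\cdot-x')\phi_y\|\,dx'+\varepsilon .
\]

Indeed, $\Xi_\lambda\cc(g_\lambda\phi_y)=\cc(g_\lambda\phi_y)(\Xi_\lambda-a)$, and therefore
\begin{multline*}
\mathsf B=\int_{\ell\ge\varepsilon}\cc(g_\lambda\phi_y)\Xi_\lambda\,d\lambda-aK_>(0)\cc\\
+a\int\cc_{x'}^*\cc_{x'}\,\cc\bigl(K_<(\cdot-x')\phi_y\bigr)\,dx'-\cc\bigl((K_<*\rho)\phi_y\bigr).
\end{multline*}
The second and the fourth terms have norms $O(\varepsilon)$. In the third term we use
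\[
|\ex{\cc^*\cc_{x'}^*\cc_{x'}\cc(\phi)}|=|(\cc\,\cc_{x'}\Psi,\cc(\phi)\cc_{x'}\Psi)|\le\|\phi\|\rho_\Psi(x').
\]
This proves the first inequality in \eqref{B}. Further,
\[
\mathsf B\cc^*+\cc^*\mathsf B=\int|\phi_y|^2\Phi\,dx-a\iint\frac{\phi_y(x')\overline{\phi_y(x)}}{|x-x'|}\,\cc_{x'}^*\cc_x\,dxdx' .
\]
The double integral is a non-negative operator, and the expectation of the first term is at most $\cJ(y)$. The second inequality in \eqref{B} follows.

\smallskip
\emph{Step 2. Averaging over magnetic lines.} Let $\tilde\phi_y(y',z)=\jb{|y'-y|/\varepsilon}^2\phi_y(y',z)$, so that $\|\tilde\phi_y\|\le C$. Let $g$ be supported in a ball with center $(y_0,z_0)$ and radius $2\ell$, where $\ell\ge\varepsilon$. Then $\|g\phi_y\|\le C\jb{|y-y_0|/\ell}^{-2}\|g\tilde\phi_y\|$, and hence
\begin{equation}\label{av}
\Bigl(\int_Y\|g\phi_y\|\,dy\Bigr)^2\le C\min(\ell,R)^2\int_Y\|g\tilde\phi_y\|^2\,dy .
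\end{equation}
We take $g=g_\lambda$ and integrate:
\[
\int_{\ell\ge\varepsilon}\Bigl(\int_Y\|g_\lambda\phi_y\|\,dy\Bigr)^2d\lambda\le CR^2\int_0^\infty\min(\ell,R)^2\ell^{-2}\,d\ell\le CR^3 .
\]
Next we take $g=K_<(\cdot-x')$, so $\|g\|^2\le C\varepsilon$. On our lines $u\le CR^4$, and hence $\psi_y^2\le CR^2$ by Proposition~\ref{p-loc}(i). The right-hand side of \eqref{av} is then $O(\varepsilon^3R^2)$. Since $aN\varepsilon\le C$, we obtain
\[
\int_Y\cJ\,dy\le CR^{3/2}\ex\cD^{1/2}+o(R^2).
\]
Recall that $|Y|\ge c_\eta R^2$. By \eqref{fluct} and Chebyshev's inequality there is $y\in Y$ with
\begin{equation}\label{good}
\cJ(y)\le C_\eta(|\mu|Q_0)^{1/2}+o(1),\qquad\cX(y)=o(1).
\end{equation}

\emph{Step 3. Trial states.} The occupation number of $\phi_y$ is $\|\cc\Psi\|^2=(\psi_y,\Gamma_y\psi_y)$. If $Y=Y_-$, then $\cX(y)\ge|e|(1-\|\cc\Psi\|^2)$, so $\|\cc\Psi\|\to1$. We use $\cc\Psi$ as a trial state for $H_{N-1}$:
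\[
I_N\|\cc\Psi\|^2\le-\operatorname{Re}\ex{\cc^*[\cc,H]}+\varepsilon .
\]
With \eqref{comm}, \eqref{B} and \eqref{good} this gives \eqref{rem}. If $Y=Y_+$, then $\cX(y)\ge e\|\cc\Psi\|^2$, so $\|\cc^*\Psi\|\to1$. We use $\cc^*\Psi$ as a trial state for $H_{N+1}$:
\[
-I_{N+1}\|\cc^*\Psi\|^2\le\operatorname{Re}\ex{[\cc,H]\cc^*}+\varepsilon .
\]
This gives \eqref{add}.
\end{proof}

\subsection{Excessive negative charge}

\begin{proposition}\label{p-exc}
If $R$ is large and $E_N$ is an eigenvalue, then $aN-q\le C|\mu|R$.
\end{proposition}

\begin{proof}
We apply Lieb's argument \cite{L2} to the exterior electrons. We may assume that $Q=aN-q\ge0$. Let $\Psi$ be a ground state. Let $\chi_{\rm in}$ and $\chi_{\rm out}$ be smooth cut-off functions on the scale $R$, with values in $[0,1]$. The first equals $1$ for $|x|\le3R/2$ and $0$ for $|x|\ge2R$. The second equals $0$ for $|x|\le3R$ and $1$ for $|x|\ge4R$.

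Put $\varphi=\chi_{\rm out}|x|^{1/2}$, so that $|\nabla\varphi|^2\le CR^{-1}(1-\chi_{\rm in})$. We multiply the eigenvalue equation by $a\varphi(x_j)^2\bar\Psi$ and sum over $j$. Since $H_{N-1}\ge E_N$ and $\operatorname{Re}(\varphi^2T)\ge-|\nabla\varphi|^2$, we get\footnote{We first replace $|x|$ in $\varphi$ by $\min(|x|,M)$ and then let $M\to\infty$, cf.\ \cite{L2,Se}.}
\[
\Bigl\langle a\sum_j\chi_{\rm out}(x_j)^2\Bigl(-\zeta+a\sum_{k\ne j}\frac{|x_j|}{|x_j-x_k|}\Bigr)\Bigr\rangle_\Psi\le\frac CR\Bigl\langle\int(1-\chi_{\rm in})\,d\nu\Bigr\rangle_\Psi .
\]
In the sum over $k$ we insert the factor $\chi_{\rm in}(x_k)+\chi_{\rm out}(x_k)^2\le1$. Let $m=\int\chi_{\rm out}^2\,d\nu$. By the triangle inequality the terms with $\chi_{\rm out}(x_k)^2$ contribute at least $\frac12(m^2-am)$.

In the terms with $\chi_{\rm in}(x_k)$ we replace $\nu$ by $\rho$. By \eqref{dual} the error is at most $Cm(R\cD)^{1/2}$. What remains, together with the nuclear term, is $-\int\chi_{\rm out}^2|x|V_{\rm in}\,d\nu$, where
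\[
V_{\rm in}=\zeta|x|^{-1}-|x|^{-1}*(\chi_{\rm in}\rho)=u+|\mu|+|x|^{-1}*((1-\chi_{\rm in})\rho).
\]
This function is harmonic for $|x|>2R$ and vanishes at infinity. By Theorem~\ref{thm-DM}(iii), $[(V_{\rm in})_+]_{2R}\le2|\mu|$. So the Poisson formula gives $|x|V_{\rm in}\le C|\mu|R$ for $|x|\ge3R$.

Also by \eqref{dual} and Theorem~\ref{thm-DM}(iii),
\[
m\ge Q-C(R\cD)^{1/2},\qquad\int(1-\chi_{\rm in})\,d\nu\le Q+R+C(R\cD)^{1/2}.
\]
Combining these inequalities we obtain
\[
Q^2\le2\ex{m^2}+CR\ex\cD\le C\bigl(\mu^2R^2+R\ex\cD+Q/R+1\bigr).
\]
By \eqref{fluct} the right-hand side is at most $C(\mu^2R^2+|\mu|RQ)$ for large $R$. Hence $Q\le C|\mu|R$.
\end{proof}

\subsection{Main theorems}

We return to the original units. Recall that $\bar r$ is the radius of the Thomas-Fermi atom \eqref{TF}, and that $U$ and $w>0$ are given by Theorem~\ref{thm-BL}.

\begin{theorem}\label{thm-main}
Let $Z^3/B\to\infty$ with $B\ge Z^2$, and let $\varkappa=\frac37(6\pi)^{-2/3}w$.
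\begin{enumerate}
\item[(i)] For any fixed $K$, uniformly in $N\ge Z-K\bar rB^{2/3}$,
\[
\I_N=\Bigl(\varkappa B^{2/3}-\frac{N-Z}{\bar r}\Bigr)_++o(B^{2/3}).
\]
In particular $\I_Z=(\varkappa+o(1))B^{2/3}$.
\item[(ii)] $N_c-Z=(\varkappa+o(1))\,\bar rB^{2/3}$. The same asymptotics holds for the largest $N$ with $\I_N>0$.
\item[(iii)] $\E_Z-\min_N\E_N=(\frac12\varkappa^2+o(1))\,\bar rB^{4/3}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\xi_N=(aN-\zeta)/R=a^2(N-Z)/\bar r$, and note that $\varkappa B^{2/3}=a^{-2}\bar w$. By Proposition~\ref{p-exc} and Theorem~\ref{thm-DM}(iii), $\limsup\xi_{N_c}\le\bar w+C|\mu|$ for every $\mu<0$. Hence
\begin{equation}\label{Nc}
\limsup\xi_{N_c}\le\bar w .
\end{equation}

To prove (i) it suffices to show that $I_N\to(\bar w-\xi)_+$ along every sequence with $\xi_N\to\xi\in(-\infty,+\infty]$. If $\xi>\bar w$, then $I_N=0$ eventually, by \eqref{Nc}.

Let $\mu_0=\xi-\bar w\le0$ and take $\mu<\mu_0$. By Theorem~\ref{thm-DM}(iii), $Q/R\to\mu_0-\mu>0$ both for $N$ and for $N-1$. In \eqref{rem} we let $\mu\uparrow\mu_0$ and then $\eta\to0$. This gives $\limsup I_N\le|\mu_0|$. If $\mu_0<0$, then \eqref{add} applied to $N-1$ gives $\liminf I_N\ge|\mu_0|$ in the same way. If $\mu_0=0$, this inequality is trivial. So (i) is proven.

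Statement (ii) follows from (i) and \eqref{Nc}. Statement (iii) follows by summing (i) over $Z<N\le N_c$.
\end{proof}

\begin{theorem}\label{thm-pot}
In the framework of Theorem~\ref{thm-main}(i) let $\Psi$ be a ground state of $\mathsf H_N$, and let $W_\Psi=Z|x|^{-1}-|x|^{-1}*\rho_\Psi$. Then, with $a=(6\pi/B)^{1/3}$,
\[
a^2\bigl(W_\Psi((\bar r-as)\omega)-\I_N\bigr)\to|\omega_3|^{4/3}U\bigl(|\omega_3|^{-1/3}s\bigr)\qquad\text{in }L^1_{\rm loc}(\bR_s\times\bS^2_\omega).
\]
\end{theorem}

\begin{proof}
By \eqref{Nc} we may assume that $\xi_N\to\bar w+\mu_0$ with $\mu_0\le0$. Take $\mu<\mu_0$. After scaling,
\[
W_\Psi-(u-\mu)=(K_>+K_<)*(\rho-a\rho_\Psi).
\]
The term with $K_<$ has $L^1$-norm $O(\varepsilon^2\zeta)=o(1)$. The term with $K_>$ has Dirichlet integral at most $4\pi\ex\cD$. So the mean of its absolute value over any sphere of radius $\asymp R$ is at most $C(\ex\cD/R)^{1/2}$. By \eqref{fluct} this does not exceed $C(|\mu|(\mu_0-\mu))^{1/2}+o(1)$. Now apply Theorem~\ref{thm-DM}(i), recall that $I_N\to-\mu_0$, and let $\mu\uparrow\mu_0$.
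\end{proof}

\begin{remark}
By Theorem~\ref{thm-pot}, just outside the boundary layer of the neutral atom the potential is $a^{-2}w(\frac37-|\omega_3|^{4/3})$ to leading order. It is negative near the poles and positive near the equator, although the density is spherically symmetric to leading order.
\end{remark}

\appendix
\section{Appendix: Pointwise Weyl estimate}\label{sA}

\begin{proof}[Proof of Proposition~\ref{p-weyl}]
Fix a point $z_1$. Let $G(\lambda)$ be the kernel of $(h_V-\lambda)^{-1}$ at $(z_1,z_1)$. Let $G_0(\lambda)=\frac i2(V(z_1)+\lambda)^{-1/2}$ be the same quantity for the constant potential $V(z_1)$.

For $\eta\ge\Lambda$ let $k=(V+i\eta)^{1/2}$ lie in the first quadrant, and put
\[
g(z)=\frac i2\bigl(k(z)k(z_1)\bigr)^{-1/2}\exp\Bigl(i\operatorname{sgn}(z-z_1)\int_{z_1}^zk\Bigr).
\]
Then $(h_V-i\eta)g=\delta_{z_1}-bg$, where $b=k^{1/2}(k^{-1/2})''$ satisfies $|b|\le C\Lambda$. Since $\operatorname{Im}k\ge\eta/(2|k|)$, we have $\|g\|^2\le(2\eta|k(z_1)|)^{-1}$. The Green function with pole $z_1$ equals $g+(h_V-i\eta)^{-1}bg$, so its norm is at most $C\|g\|$. Evaluating it at $z_1$ we get
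\begin{equation}\label{GG}
|G(i\eta)-G_0(i\eta)|\le C\Lambda\|g\|^2\le C\Lambda\eta^{-1}(\eta+|V(z_1)|)^{-1/2}.
\end{equation}

Now we follow Pleijel \cite{Pl}. The functions $G$ and $G_0$ are Stieltjes transforms of measures $\mathsf m$ and $\mathsf m_0$, and we need to estimate $(\mathsf m-\mathsf m_0)((-\infty,0))$. Since $V$ is bounded, the resolvent identity gives $G-G_0=O(|\lambda|^{-3/2})$ at infinity in the left half-plane. So Cauchy's formula yields
\[
\pi(\mathsf m_0-\mathsf m)((-\infty,0))=\int_\Lambda^\infty\operatorname{Re}(G-G_0)(i\eta)\,d\eta+\int\arctan(\Lambda/E)\,d(\mathsf m-\mathsf m_0)(E).
\]
The function $\arctan(\Lambda/E)$ differs from $\Lambda E/(E^2+\Lambda^2)$ by $O(\Lambda^2/(E^2+\Lambda^2))$. Hence the last integral is at most $C\Lambda(|G(i\Lambda)|+|G_0(i\Lambda)|)$ in absolute value. It remains to insert \eqref{GG} in both terms.
\end{proof}

\end{document}
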